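\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\dl}{\partial}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\Ric}{Ric}

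\begin{document}

\title[Area and genus of a minimal surface]{An upper bound for the area and genus of a minimal surface in manifolds with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed Riemannian manifold of dimension $n\geq3$ with $\Ric\geq-(n-1)$ and volume $V$ contains a closed branched minimal surface of area at most $C(n)(V^{2/n}+V)$ and genus at most $C(n)(1+V)$. No lower bound for the volume is needed, and nothing is assumed about the diameter or the topology. The surface comes from a sweepout whose fibers have controlled area and a controlled number of cells.
\end{abstract}
\maketitle

\section{Introduction}
Our main result is the following.

\begin{theorem}\label{main}
Let $M$ be a closed Riemannian manifold of dimension $n\geq 3$ with $\Ric\geq-(n-1)$ and volume $V$. Then $M$ contains a closed branched minimal surface $\Sigma$ with
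$$\area(\Sigma)\leq C(n)\,(V^{2/n}+V),\qquad \genus(\Sigma)\leq C(n)\,(1+V).$$
\end{theorem}

A closed branched minimal surface is a nonconstant conformal harmonic map from a closed connected Riemann surface, and its genus is that of the domain. Such a map defines a $2$-dimensional stationary integral varifold. When $\Ric\geq0$, rescaling gives $\area(\Sigma)\leq C(n)V^{2/n}$ and $\genus(\Sigma)\leq C(n)$.

Stationary integral varifolds exist in every closed manifold by the work of F.~Almgren and J.~Pitts \cite{Pit}. A.~Nabutovsky and R.~Rotman \cite{NR} bounded their least mass by homological filling functions. Using this and the structure theory of J.~Cheeger and A.~Naber \cite{ChN2}, N.~Wu and Z.~Zhu \cite{WZ} found a stationary integral $2$-varifold of area at most $F(v,D)$ in every closed $4$-manifold with $|\Ric|\leq3$, $H_1(M;\Z)=0$, volume greater than $v$ and diameter at most $D$. Theorem~\ref{main} removes the restriction on the dimension, the upper Ricci bound, the homological assumption and the lower volume bound. In their setting it allows $F=CD^2e^{4D}$. It also replaces the varifold by a classical surface of bounded genus.

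For hypersurfaces, area bounds in terms of the volume and a lower Ricci bound are due to P.~Glynn-Adey and Ye.~Liokumovich \cite{GL} and to S.~Sabourau \cite{Sa}. The closest result that controls the genus as well is that of Liokumovich and X.~Zhou \cite{LZ}, for $3$-manifolds with $\Ric>0$. In higher codimension, branched minimal surfaces were constructed by J.~Sacks and K.~Uhlenbeck \cite{SU} in manifolds that are not aspherical, by D.~R.~Cheng and Zhou \cite{CZ} in dimensions $4$ and $5$, and by H.~T.~Nguyen \cite{Ng} in all dimensions $n\geq4$. The area and genus bounds in \cite{Ng} depend on the metric and on a triangulation. The main point of Theorem~\ref{main} is that the genus stays bounded when $M$ collapses, while the area has the optimal order.

The proof has two parts. The first is a min-max theorem with no curvature assumption.

\begin{theorem}\label{minmax}
If a closed Riemannian manifold of dimension $n\geq3$ admits a $\Lambda$-sweepout, then it contains a closed branched minimal surface whose area and genus are at most $C(n)\Lambda$.
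\end{theorem}

Our sweepouts are a variant of the homology sweepouts of \cite{NRS}, in which the number of cells is counted along with the area. Throughout the paper $M$ is connected, and chains and homology have coefficients in $\Z_2$. We write $\Cc_*(M)$ for the complex of smooth singular chains.

\begin{definition}
The \emph{size} of a smooth singular simplex $\varphi:\Delta^q\to M$ is $1+\sup_P\area(\varphi|_{P\cap\Delta^q})$, where $P$ runs over affine $2$-planes. A \emph{singular complex} $S$ is a finite set of smooth singular simplices that is closed under taking faces. Its size is the sum of the sizes of its simplices. Gluing their domains gives a polyhedron $|S|$ with a map to $M$. The size of a chain is the size of the smallest singular complex that carries it.
\end{definition}

\begin{definition}
A \emph{$\Lambda$-sweepout} of $M$ consists of a finite simplicial complex $T$ of dimension at most $n-2$ and, for each vertex $t$, a singular complex $S_t$ of size at most $\Lambda$, with the following property. If $S_\tau=\bigcap_{t\in\tau}S_t$ for each simplex $\tau$ of $T$, then the natural map from $\Ee=\bigcup_\tau\tau\times|S_\tau|$ to $M$ is nonzero on $H_n$.
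\end{definition}

The second part is the construction of such a sweepout.

\begin{theorem}\label{sweep}
Let $M$ be a closed Riemannian manifold of dimension $n\geq3$ with $\Ric\geq-(n-1)$ and $\vol(M)\leq V$, where $V\geq1$. Then $M$ admits a $C(n)V$-sweepout.
\end{theorem}

\begin{remark}
Theorems~\ref{minmax} and~\ref{sweep} give Theorem~\ref{main} when $V\geq1$. When $V<1$ we first scale the metric up to unit volume, which preserves the Ricci bound. The constant $C(n)$ comes from compactness arguments and is not explicit.
\end{remark}

\begin{remark}
Small round spheres show that the order $V^{2/n}$ is optimal. One cannot ask for genus zero. Indeed, take the product of a Berger $3$-sphere with fibers of length $2\pi\ep$ and a fixed flat torus. Its sectional curvature lies in $[0,4]$ and its volume tends to $0$ with $\ep$, while every branched minimal sphere has area at least $\pi$ by the Gauss--Bonnet formula. Moreover, an integral filling of the $k$-fold fiber has area at least $\pi k$. So the filling function used in \cite{WZ} has no bound independent of $v$.
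\end{remark}

\begin{remark}
Neither bound in Theorem~\ref{main} can be made independent of $V$. Congruence covers of a closed arithmetic hyperbolic manifold have injectivity radius at least $c\log V$. By monotonicity and the Gauss--Bonnet formula, their minimal surfaces have area and genus at least a positive power of $V$. We do not know whether linear growth is optimal, or whether genus at most one can be achieved when $V$ is small.
\end{remark}

We now outline the proof of Theorem~\ref{sweep}. We cover $M$ by balls of the largest radius at which the volume is still a definite fraction of the Euclidean volume. In such a ball, a short loop that contracts nearby bounds a disk of controlled area (Section~\ref{fill}). Apart from $CV$ balls of unit size, all these balls have small relative volume, so there the map to the nerve can be pushed into the $(n-1)$-skeleton. If its $1$-dimensional fibers were locally null-homologous, the filling argument of M.~Gromov \cite{Gr} and of \cite{NR} would give the sweepout. The Berger spheres show that they need not be.

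The main step (Section~\ref{circ}) is that a fiber which is not locally null-homologous is homologous to a short circle, and that this circle is the same up to \emph{homotopy} at most points of the ball. The circles of neighboring balls are therefore joined by thin annuli. A chain of annuli of any length is again an annulus, so no genus accumulates. We then apply a Urysohn width inequality to the set of circles, with distance measured by the area of these annuli.

Section~\ref{prelim} contains the local results. Theorem~\ref{sweep} is proved in Section~\ref{global} and Theorem~\ref{minmax} in Section~\ref{mm}.

\section{Preliminaries}\label{prelim}
In Sections~\ref{prelim} and~\ref{global} all manifolds $M$, $M_i$ are closed and $n$-dimensional with $\Ric\geq-(n-1)$.

\subsection{Structure theory for lower Ricci bounds}
We use the Bishop--Gromov inequality freely. We also use the segment inequality \cite{CC1}: for $R\leq10$, the minimizing geodesic $c:[0,1]\to M$ between two uniformly random points of $B(x,R)$ spends expected time at most $C(n)\vol(W\cap B(x,2R))/\vol B(x,R)$ in a set $W$.

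A ball $B(x,r)$ is \emph{$v$-noncollapsed} if $r\leq1$ and its volume is at least $vr^n$. It is \emph{$\de$-close} to a homogeneous space if its Gromov--Hausdorff distance from a ball of radius $r$ in that space is at most $\de r$. It is \emph{$\de$-Euclidean} if $r\leq\de$ and it is $\de$-close to $\R^n$. A radius $r\leq\de$ is \emph{$\de$-conical at $x$} if $B(x,r/\de)$ is within pointed Gromov--Hausdorff distance $\de r$ of a ball about the vertex of a metric cone. The next two theorems collect known results.

\begin{theorem}\label{known1}
Let $\ep>0$.
\begin{enumerate}
\item \textup{(\cite{Co,CC2}, \cite[Theorem 7.10]{CJN})} There is $\de(n,\ep)>0$ with the following property. If $B(z,s)$ is $\de$-Euclidean, then all balls of radius at most $s/2$ centered in $B(z,s/2)$ are $\ep$-Euclidean, and there is a smooth $2$-Lipschitz embedding $B(z,s/4)\to\R^n$ that changes distances by at most $\ep s$.
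\item \textup{(\cite{CC1})} If $B(x,r)$ is $v$-noncollapsed, all but $C(n,v,\ep)$ of the radii $100^{-j}r$, $j\geq0$, are $\ep$-conical at $x$.
\item \textup{(\cite{ChN1}, with \cite{CC2})} If $B(x,r)$ is $v$-noncollapsed and $0<t<1$, the set of $z\in B(x,r)$ for which $B(z,tr)$ is not $\ep$-Euclidean has volume at most $C(n,v,\ep)t^{3/2}r^n$.
\item \textup{(\cite{CC1}, with the maximal inequality; cf.\ \cite{KW})} There is $\de(n,\ep)>0$ with the following property. Suppose that $s\leq\de$ and $B(x,s/\de)$ is $\de^2$-close to $\R^{n-1}$. Then for all $z\in B(x,s)$ outside a set of relative volume $\ep$, and all $r\leq s$, the ball $B(z,r/\ep)$ is within pointed Gromov--Hausdorff distance $\ep r$ of a ball in some product $\R^{n-1}\times Y'$.
\item \textup{(\cite{CoN})} For $\eta>0$ there is $\tau(n,\ep,\eta)>0$ with the following property. Let $c:[0,1]\to M$ be a minimizing geodesic of length between $\eta$ and $20$. If $t,t'\in[\eta,1-\eta]$, $|t-t'|\leq\tau$ and $r\leq\tau$, then $d_{GH}(B(c(t),r),B(c(t'),r))\leq\ep r$.
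\end{enumerate}
\end{theorem}

\begin{theorem}\label{known2}
Let $(M_i,p_i)$, with normalized volume, converge to $(Y,p,\nu)$. Then $Y$ satisfies the Bishop--Gromov and Poincar\'e inequalities, and the following hold.
\begin{enumerate}
\item \textup{(\cite{CC2})} If $\vol B(p_i,1)\to0$, then $Y$ has Hausdorff dimension at most $n-1$. Otherwise it has dimension $n$, and outside a set of dimension at most $n-2$ all tangent cones are $\R^n$.
\item \textup{(\cite{CoN,Ki})} Let $k$ be the largest integer such that some point has $\R^k$ as its only tangent cone. Then $\nu$-almost every point has this property.
\item \textup{(\cite{Gi})} A compactly supported Lipschitz map $Y\to\R^l$ is a uniform limit of Lipschitz maps $F$ with bounded Laplacian whose Gram matrices $Q=(\langle\nabla F^a,\nabla F^b\rangle)$ lie in $W^{1,2}$.
\item \textup{(\cite{AH,ABS})} For such an $F$, suppose that the average of $|Q-I|$ over $B(y,s)$ tends to $0$ with $s$. Then every blow-up of $(Y,F-F(y))$ at $y$ is a product $\R^l\times Y'$ with its projection to $\R^l$.
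\end{enumerate}
\end{theorem}

\subsection{Filling loops in noncollapsed balls}\label{fill}
For a Lipschitz loop $\ga$, let $A(\ga)\in[0,\infty]$ be the infimum of the areas of Lipschitz disks in $M$ bounded by $\ga$. An \emph{$(x,r)$-loop} is a loop through $x$ of length at most $r$ that is null-homotopic in $B(x,2r)$. Let $A(x,r)$ be the supremum of $A(\ga)$ over all $(x,r)$-loops.

We bound $A(x,r)$ by gaining a factor at conical scales and losing a bounded factor at the others. A scheme of this kind appears for $1$-forms in \cite{Ch}, where the subdivision step is credited to Sun, Wang and Zhang. Finiteness of a nerve is used for the same purpose in \cite{WZ}. We begin with the counting argument of M.~Anderson \cite{An}.

\begin{lemma}\label{count}
If $B(x,r)$ is $v$-noncollapsed, the paths of length at most $r$ from $x$ to a point $y$ fall into at most $C(n,v)$ homotopy classes in $B(x,2r)$.
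\end{lemma}
\begin{proof}
Suppose that there are $m\geq1$ classes. In the universal cover of $B(x,2r)$, each point of $B(y,r)$ has $m$ lifts at distance less than $2r$ from a fixed lift of $x$. Bishop's inequality applies to this ball of the cover, so $m\vol B(y,r)\leq C(n)r^n$.
\end{proof}

\begin{lemma}\label{subdiv}
Let $B(x,r)$ be $v$-noncollapsed. Suppose that at most $L$ loops of length at most $Lr$ bound a singular surface in $B(x,Lr)$. Then they bound a singular surface made of at most $C(n,v,L)$ triangles and quadrilaterals, each bounded by a $(z,r/100)$-loop with $z\in B(x,Lr)$. If the first surface is a disk or an annulus, so is the second.
\end{lemma}
\begin{proof}
Put $s=r/1000$ and let $\{z_i\}$ be a maximal $s$-separated subset of $B(x,Lr)$. Sort the paths of length at most $3s$ from $z_i$ to $z_j$ by homotopy in $B(z_i,6s)$, and choose one from each class. These paths are the edges of a graph. Attach a $2$-cell along each closed path of three edges that is a $(z_i,r/100)$-loop for one of its vertices. By Lemma~\ref{count} the resulting complex $X$ has at most $C(n,v,L)$ cells.

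Divide the loops into a bounded number of arcs of length at most $s$. We may assume that the surface is Lipschitz. Triangulate it finely, and glue along each arc a fan of triangles mapped into that arc. The boundary edges are now exactly the arcs. Join each vertex to a nearest $z_i$ by a minimizing geodesic, and replace each edge, extended by two such geodesics, by the chosen path in its class. Every triangle becomes a $2$-cell of $X$. The given loops become edge loops of bounded combinatorial length, and each arc is joined to its edge by a quadrilateral of the required kind.

Thus the edge loops bound a triangulated surface in $X$, which is a disk or an annulus if the original one was. Choose such a surface with the fewest triangles. There are only finitely many combinatorial possibilities for $X$ and the edge loops, so this number is at most $C(n,v,L)$.
\end{proof}

\begin{lemma}\label{eucl}
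There is $\de_0(n)>0$ such that if $B(z,s)$ is $\de_0$-Euclidean, then every loop $\ga$ through $z$ of length $\ell\leq s/100$ is null-homotopic in $B(z,2\ell)$ and satisfies $A(\ga)\leq C(n)\ell^2$.
\end{lemma}
\begin{proof}
For $z'\in B(z,2\ell)$ and $\ell'\leq\ell$, let $b(z',\ell')$ be the supremum of $A(\ga)/\ell'^2$ over loops through $z'$ of length at most $\ell'$. Take such a loop and rescale so that $\ell'=1$. Let $\tau=\tau(n)$ be small; the constants $C$ below do not depend on it. If $\de_0$ is small, Theorem~\ref{known1}(1) gives a $2$-Lipschitz embedding $u:B(z',10)\to\R^n$ with $u(z')=0$ that changes distances by at most $\tau$. Its image contains the ball of radius $5$. Put $w=u^{-1}$. The loop contracts in the $w$-image of the unit ball, which proves the first assertion.

The singular values of $dw$ are at least $1/2$, so $|dw|$ and $|\Lambda^2dw|$ are at most $C|\det dw|$. Since $w$ maps a ball of radius $\tau$ into a ball of radius $2\tau$, the average of $|\det dw|$ over such a ball is at most $C$. Divide $\ga$ by points $z_k$ into at most $2/\tau$ arcs of length at most $\tau$, and let $P$ be the polygon with vertices $u(z_k)$. Translate $P$, and the cone over $P$ from the origin, by a uniformly random vector of length at most $\tau$. By Fubini's theorem, for some translation the $w$-image $\ga'$ of the polygon has length at most $C$ and $A(\ga')\leq C$.

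The $k$th side of $\ga'$ lies within $4\tau$ of $z_k$. Cut it into arcs of length at most $\tau$ and join their ends to $z_k$. This divides the annulus between $\ga$ and $\ga'$ into at most $C/\tau$ loops of length at most $10\tau$. Hence
$$b(z',\ell')\leq C+C\tau\max_k b(z_k,10\tau\ell').$$
Choose $\tau\leq1/100$ with $C\tau\leq1/2$ and iterate. The centers stay in $B(z,2\ell)$, and $b$ stays bounded as $\ell'\to0$ because $M$ is smooth. Therefore $b(z,\ell)\leq2C$.
\end{proof}

\begin{lemma}\label{push}
There are $\de_c>0$ and $C$, depending on $n$ and $v$, with the following property. Let $B(y,r)$ be $v$-noncollapsed and let $r$ be $\de_c$-conical at $y$. Let $\ga$ be a loop of length at most $r$ in $\bar B(y,tr)$, where $t\leq4$. Then $\ga$ is freely homotopic in $B(y,(t+1)r)$ to a loop $\ga''$ through $y$ of length at most $r/100$, and
$$A(\ga)\leq A(\ga'')+1000\sup_{z\in\ga}A(z,r/100)+Cr^2.$$
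\end{lemma}
\begin{proof}
We first move $\ga$ into the regular region. Put $s=r/1000$, and divide $\ga$ by points $z_k$ into $1000$ arcs of length at most $s$. Choose $w_k\in B(z_k,s)$ uniformly and independently, and join it to $z_k$ by a minimizing geodesic. Lift the path $w_kz_kz_{k+1}w_{k+1}$ to the universal cover of $B(z_k,20s)$, join its ends by a minimizing geodesic, and let $c_k$ be the projection of that geodesic. The paths $c_k$ form a loop $\ga'$ of length at most $3r$. It differs from $\ga$ by $1000$ quadrilaterals, which are $(z_k,r/100)$-loops.

Let $\de$ be given by Theorem~\ref{known1}(1) for $\ep=\de_0/2$. Let $W$ be the set of $w\in B(y,6r)$ for which $B(w,2\eta r)$ is not $\de$-Euclidean. By Theorem~\ref{known1}(3) and Lemma~\ref{count}, the preimage of $W$ in the ball $B(\tilde z_k,4s)$ of the cover has volume at most $C\eta^{3/2}r^n$. The two lifted endpoints are independent, with densities at most $Cr^{-n}$ on $B(\tilde z_k,2s)$. By the segment inequality in the cover, the probability that $w_k\in W$ or that $c_k$ has length at least $\eta r$ in $W$ is at most $C\eta^{1/2}$. So for a small $\eta=\eta(n,v)$ we can avoid all these events. Then every point of $\ga'$ is at distance less than $\eta r$ from the complement of $W$. It is therefore the center of a $\de_0/2$-Euclidean ball of radius $\eta r$.

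We claim that $\ga'$ can be joined to a loop $\ga''$ as in the statement, by a homotopy in $B(y,(t+1)r)$ and by an annulus of area at most $Cr^2$. Otherwise there are counterexamples with $\de_c\to0$ and $C\to\infty$. Rescale so that $r=1$. Along a subsequence the manifolds converge to a metric cone, and the loops $\ga'$ converge to a Lipschitz loop $\ga_\infty$. Consider the dilations $\lambda\ga_\infty$ for $10^{-4}\leq\lambda\leq1$. The balls of radius $\lambda\eta$ centered on $\lambda\ga_\infty$ are $\de_0/2$-close to $\R^n$. Fix a fine grid on this annulus, lift its vertices to the manifolds, and join them by minimizing geodesics, keeping $\ga'$ as the outer boundary. Far enough along the sequence, Lemma~\ref{eucl} applies to every cell. The inner boundary, joined to $y$ by a geodesic run in both directions, has length less than $1/100$. We obtain the required homotopies, and annuli of uniformly bounded area, a contradiction.
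\end{proof}

\begin{proposition}\label{quad}
If $B(x,r)$ is $v$-noncollapsed, then $A(x,r)\leq C(n,v)r^2$.
\end{proposition}
\begin{proof}
All balls of radius at most $r$ centered in $B(x,10r)$ are $v'(n,v)$-noncollapsed, and we apply the lemmas with $v'$. Put $r_j=100^{-j}r$. Call $j$ \emph{good at $y$} if $r_j$ is $\de_c$-conical at $y$, and if every loop through $y$ of length at most $r_{j+1}$ that is null-homotopic in $B(y,5r_j)$ is a $(y,r_{j+1})$-loop.

At each $y\in B(x,10r)$, all but $C(n,v)$ indices are good. To see this, let $X_j$ be the set of free homotopy classes in $B(y,2r_j)$ that contain a loop through $y$ of length at most $r_j$. By Lemma~\ref{count}, $|X_j|\leq C$. By Lemma~\ref{push}, the natural map $X_{j+1}\to X_j$ is onto whenever $r_j$ is $\de_c$-conical, and by Theorem~\ref{known1}(2) this holds with at most $C$ exceptions. A bounded sequence of positive integers that decreases at most $C$ times changes a bounded number of times. So with a bounded number of exceptions these maps are bijective. Finally, $j$ is good if $r_j$ is $\de_c$-conical and $X_{j+1}\to X_{j-1}$ is injective.

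Put $a_j(z)=A(z,r_j)/r_j^2$. Lemma~\ref{subdiv} gives
\begin{equation}\label{bad}
a_j(z)\leq C\sup_{B(z,2r_j)}a_{j+1}.
\end{equation}
If $j$ is good at some $y\in B(z,3r_j)$, then Lemma~\ref{push} turns each $(z,r_j)$-loop into a $(y,r_{j+1})$-loop, and so
\begin{equation}\label{good}
a_j(z)\leq\tfrac18\sup_{B(z,3r_j)}a_{j+1}+C.
\end{equation}
The functions $a_j$ are uniformly bounded for large $j$ since $M$ is smooth, and hence finite for all $j$. Start from $x_0=x$. At $x_j$ use \eqref{good} if it is available and \eqref{bad} otherwise, and let $x_{j+1}$ be a point where at least half of the supremum is attained. The points $x_j$ converge to some $y$. If \eqref{bad} is used at step $j$, then $d(x_j,y)\leq2r_j+3r_j/99<3r_j$, so $j$ is not good at $y$. This happens at most $C(n,v)$ times. At all other steps $a_j(x_j)\leq a_{j+1}(x_{j+1})/4+C$. It follows that $a_0(x)\leq C(n,v)$.
\end{proof}

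Call two loops \emph{parallel in $U$} if they bound a singular annulus in $U$.

\begin{corollary}\label{chains}
Let $B(x,r)$ be $v$-noncollapsed.
\begin{enumerate}
\item Two loops of length at most $Lr$ that are parallel in $B(x,Lr)$ bound an annulus of area at most $C(n,v,L)r^2$ in $M$.
\item If a $1$-cycle consists of at most $L$ smooth paths of length at most $Lr$ and is null-homologous in $B(x,Lr)$, then it bounds a $2$-chain of size at most $C(n,v,L)$ in $M$.
\end{enumerate}
\end{corollary}
\begin{proof}
Combine Lemma~\ref{subdiv} and Proposition~\ref{quad}. In (2), we first arrange the paths into loops, which then bound a singular surface. At the end we smooth the triangles, changing their area arbitrarily little. Reversing or subdividing a path costs a bounded number of simplices of zero area.
\end{proof}

\subsection{Circles in collapsed balls}\label{circ}
Let $Z_\ell=\R^{n-1}\times\R/\ell\Z$, with $Z_0=\R^{n-1}$ and $Z_\infty=\R^n$. An approximation of $B(x,r)$ by a ball in $Z_\ell$ sends $x$ to a point whose $\R^{n-1}$-coordinate is close to that of the center. So when $\ell\ll r$ it restricts to approximations of the smaller balls about $x$.

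Let $U\subset M$ be open and let $u:U\to\R^{n-1}$ be continuous with compact zero set. We write $[u]\in H_1(U)$ for the Poincar\'e dual of the pullback of the generator of $H^{n-1}(\R^{n-1},\R^{n-1}\setminus0)$. This class comes from any neighborhood of the zero set, and it is additive over disjoint neighborhoods. It is unchanged by homotopies with compact zero set and by linear isomorphisms of $\R^{n-1}$. We use the same notation for maps to the round sphere $S^{n-1}=\R^{n-1}\cup\{\infty\}$.

\begin{definition}
Fix a small $\de_1=\de_1(n)$. A point $x$ is \emph{cylindrical at scale $\ell$} if $0<\ell\leq\de_1^2$ and $B(x,\ell/\de_1)$ is $\de_1^2$-close to $Z_\ell$. It is \emph{$(\de,s)$-flat} if $s\leq\de$, the ball $B(x,s)$ is $\de$-close to $\R^{n-1}$, and each $B(x,r)$ with $r\leq s$ is $\de$-close to some $Z_\ell$, $0\leq\ell\leq\infty$.
\end{definition}

\begin{lemma}\label{cyl}
If $x$ is cylindrical at scale $\ell$, there is a smooth loop $\ga_x$ through $x$ of length at most $2\ell$ with the following properties.
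\begin{enumerate}
\item Every loop in $B(x,10\ell)$ is freely homotopic in $B(x,100\ell)$ to a power of $\ga_x$.
\item If $x'$ is cylindrical at a scale $\ell'\leq\ell$ and $d(x,x')\leq\ell$, then $\ell'\geq\ell/2$, and $\ga_x$ and $\ga_{x'}$ are parallel in $B(x,100\ell)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Theorem~\ref{known1}(1), all balls of radius at most $\ell/20$ centered in $B(x,100\ell)$ are as Euclidean as we wish when $\de_1$ is small. By Lemma~\ref{eucl}, loops of length at most $\ell/2000$ in this region contract within twice their length. The same is true in $Z_\ell$. So loops and homotopies can be transferred in both directions through the approximation, by subdividing them finely and joining the images of the vertices by minimizing geodesics. A loop transferred there and back is homotopic to the original one. Let $\ga_x$ be the transfer of the circle factor. This proves (1).

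In (2), the ball $B(x',5\ell')$ is far from Euclidean, so $\ell'>\ell/100$. Then the two approximations describe the same region at comparable scales. As $\de_1\to0$, they differ in the limit by an isometry of flat cylinders. Such an isometry preserves the circle factor up to orientation, and (2) follows for small $\de_1$.
\end{proof}

Taking $x'=x$ shows that the choices made in defining $\ga_x$ do not matter. Call a continuous map $u:B(x,r)\to\R^{n-1}$ an \emph{$\ep$-chart} if $|u(x)|\leq\ep r$ and $u$ changes distances by at most $\ep r$.

\begin{lemma}\label{chart}
There is $\de_2(n)>0$ such that every $(\de_2,s)$-flat point $x$ is cylindrical at a scale $\ell\leq\de_1^2s$, and every $\de_2$-chart $u$ on $B(x,s)$ satisfies $[u]\in\{0,[\ga_x]\}$ in $H_1(B(x,s))$.
\end{lemma}
\begin{proof}
Let $r\,e(r)$ be the Gromov--Hausdorff distance from $B(x,r)$ to a ball of radius $r$ in $\R^{n-1}$. The function $e$ is continuous, $e(s)\leq\de_2$, and $e(r)$ tends to a positive constant $c(n)$ as $r\to0$. Choose $\de_2\ll\ep\ll\de_1$, and let $r_1$ be the largest $r\leq s$ with $e(r)=\ep$. The ball $B(x,r_1)$ is $\de_2$-close to some $Z_\ell$, and $e(r_1)=\ep$ forces $\ep/2\leq\ell/r_1\leq\de_1^2$. So $x$ is cylindrical at scale $\ell$.

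For $r\in[r_1,s]$ we have $e(r)\leq\ep$, and a partition of unity gives a $C\ep$-chart on $B(x,r)$. Take two such charts with radii $r$ and $r'\in[r/2,r]$. Since $\ep$ is small, they agree on the smaller ball up to an orthogonal map and an error $r/100$. The linear homotopy between them then has compact zero set. Hence all these charts define the same class in $H_1(B(x,s))$. On $B(x,r_1)$ we can use a chart that is within $C\de_2r_1\leq\ell$ of the $\R^{n-1}$-coordinate of the approximation by $Z_\ell$. Its zero set lies in $B(x,10\ell)$, and Lemma~\ref{cyl}(1) applies.
\end{proof}

\begin{lemma}\label{flat}
For $\de,\ep>0$ there is $\de'>0$ such that if $s\leq\de'$ and $B(x,s/\de')$ is $\de'^2$-close to $\R^{n-1}$, then the $(\de,s)$-flat points have relative volume at least $1-\ep$ in $B(x,s)$.
\end{lemma}
\begin{proof}
By Theorem~\ref{known1}(4) and compactness, it suffices to show that a limit space of the form $\R^{n-1}\times Y'$ is some $Z_\ell$. If $Y'$ is not a point, it contains a segment, so the limit has dimension at least $n$. By Theorem~\ref{known2}(1) it is noncollapsed and its singular set has dimension at most $n-2$. This set is invariant under $\R^{n-1}$, so it is empty. Hence $Y'$ is a complete $1$-manifold without boundary, that is, a circle or a line.
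\end{proof}

In the next two lemmas $(M_i,p_i)\to(Y,p,\nu)$ and $\vol B(p_i,1)\to0$. By a diagonal argument, the tangent cones of $Y$ are also collapsed limits, so they have dimension at most $n-1$. The first lemma is a Sard theorem.

\begin{lemma}\label{sard}
Let $F:Y\to\R^{n-1}$ be as in Theorem~\ref{known2}(3). For almost every $z\in\R^{n-1}$, every $y\in F^{-1}(z)$ has the following properties. Its only tangent cone is $\R^{n-1}$, and there is an invertible matrix $T_y$ such that $T_yF$ changes distances on $B(y,s)$ by $o(s)$. In particular $F^{-1}(z)$ is discrete.
\end{lemma}
\begin{proof}
The measure $\mu=|\nabla Q|^2\nu$ is finite. By the Vitali covering lemma, the set of $y$ with $\mu(B(y,s))>s^{n-3/2}$ for arbitrarily small $s$ has dimension at most $n-3/2$. Its image under $F$ is null. Let $y$ be any other point. Since $\nu(B(y,s))\geq cs^n$, the Poincar\'e inequality shows that the mean oscillation of $Q$ on $B(y,s)$ is $O(s^{1/4})$. Summing over dyadic scales, we find a matrix $Q_y$ such that the average of $|Q-Q_y|$ over $B(y,s)$ is $O(s^{1/4})$.

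Suppose that $Q_y$ is invertible, and put $T_y=Q_y^{-1/2}$. By Theorem~\ref{known2}(4), every blow-up of $T_yF$ is the projection of a tangent cone $\R^{n-1}\times Y'$. The factor $Y'$ is a point for dimension reasons. So $y$ has the stated properties.

Suppose instead that $Q_ye=0$ for a unit vector $e$, and put $h=\langle e,F\rangle$. The mean oscillation of $h$ on $B(y,2s)$ is $O(s^{9/8})$. If $h$ differs from its mean by $\beta s$ at a point of $B(y,s)$, then it differs by $\beta s/2$ on a ball of radius $c\beta s$, because $h$ is Lipschitz. Hence $\beta^{n+1}=O(s^{1/8})$. So $F(B(y,s))$ lies in a slab of width $O(s^{1+2\alpha})$, where $\alpha=1/(16n+16)$. Its Lebesgue measure is thus at most $s^{n-1+\alpha}$ for all $s\leq s(y)$. Since $\mathcal H^{n-1+\alpha}(Y)=0$, the points with $s(y)\geq1/m$ have null image for every $m$.
\end{proof}

\begin{lemma}\label{connect}
Suppose that some point of $Y$ has $\R^{n-1}$ as its only tangent cone. Then there are sets $G_i\subset B(p_i,10)$, of relative volume tending to $1$, whose points are cylindrical at scales at most $1/1000$ and whose loops $\ga_x$ are all parallel in $B(p_i,30)$.
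\end{lemma}
\begin{proof}
By Theorem~\ref{known2}(2), almost every point of $Y$ has $\R^{n-1}$ as its only tangent cone. Fix a small $\eta>0$, and let $\tau\leq1/2$ be given by Theorem~\ref{known1}(5) for $\ep=\de_2/2$. For small $s\leq\tau$, all of $B(p,21)$ except a set of arbitrarily small measure is covered, with bounded overlap, by $s$-balls whose lifts to $M_i$ satisfy the hypothesis of Lemma~\ref{flat}. So we can fix $s$ such that, for large $i$, the $(\de_2/2,s)$-flat points have relative volume at least $1-\eta\tau$ in $B(p_i,20)$.

Put $B=B(p_i,10)$, and write $o(1)$ for quantities that tend to $0$ when $i\to\infty$ and then $\eta\to0$. Consider the pairs in $B\times B$ whose minimizing geodesic $c:[0,1]\to M_i$ has length at least $\eta$ and spends time less than $\tau$ outside the $(\de_2/2,s)$-flat points. By the segment inequality, and since $\nu$ has no atoms, they have relative volume $1-o(1)$. For such a pair, Theorem~\ref{known1}(5) shows that \emph{every} point of $c([\eta,1-\eta])$ is $(\de_2,s)$-flat.

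The map $(c(0),c(1))\mapsto(c(\eta),c(1-\eta))$ is a composition of two radial contractions, each moving one endpoint toward the other. It is injective almost everywhere, and its Jacobian is at least $1-C\eta$ by volume comparison. Its image lies in the square of $B(p_i,10+20\eta)$, a ball of volume at most $(1+C\eta)\vol B$. So a fraction $1-o(1)$ of the pairs in $B\times B$ are joined by geodesics in $B(p_i,20)$ consisting of $(\de_2,s)$-flat points. By Fubini's theorem, one point is joined in this way to a fraction $1-o(1)$ of $B$.

All points on these geodesics are cylindrical by Lemma~\ref{chart}, and their scales are bounded below because $M_i$ is smooth. By Lemma~\ref{cyl}(2) their loops are parallel in $B(p_i,30)$. Now let $\eta\to0$ slowly as $i\to\infty$.
\end{proof}

\begin{proposition}\label{circle}
For $L,\ep>0$ there is $v_1(n,L,\ep)>0$ with the following property. Let $r\leq1$ and $\vol B(p,r)\leq v_1r^n$. Let $g:M\to S^{n-1}$ be $L/r$-Lipschitz and equal to $\infty$ outside $B(p,r)$, and suppose that $[g]\neq0$ in $H_1(B(p,30r))$. Then there is a set $G\subset B(p,10r)$ of cylindrical points, of relative volume at least $1-\ep$, such that the loops $\ga_x$, $x\in G$, have length at most $r/2$, are all parallel in $B(p,30r)$, and represent $[g]$ there.
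\end{proposition}
\begin{proof}
Suppose that $(M_i,p_i,g_i)$ are counterexamples with $v_1\to0$, rescaled so that $r=1$. We may assume that they converge to $(Y,p,g)$. Choose $F$ as in Theorem~\ref{known2}(3) with $|F-g|<1/10$ on the compact set $\{|g|\leq2\}$. Choose $z$ as in Lemma~\ref{sard} with $|z|<1/10$. Then $F^{-1}(z)\cap\{|g|\leq2\}$ is a finite set $\{y_1,\dots,y_m\}$, and $|g(y_k)|<1/5$.

Let $F_i:M_i\to\R^{n-1}$ be continuous maps converging locally uniformly to $F$. For large $i$ we have $|F_i-z-g_i|<1/2$ on $\{|g_i|<1\}$. So $[g_i]$ is the class of the restriction of $F_i-z$ to this set. The zeros of this restriction accumulate only at the points $y_k$. Since $[g_i]\neq0$, we have $m\geq1$, and Lemma~\ref{connect} provides the sets $G_i$.

Fix a small $s$. By Lemma~\ref{flat}, for large $i$ the $(\de_2,s)$-flat points fill at least half of the ball of radius $\de_2s/4$ about a lift of $y_k$. One of them, $x_k$, lies in $G_i$. By Lemma~\ref{sard}, $T_{y_k}(F_i-z)$ is a $\de_2$-chart on $B(x_k,s)$. These balls are disjoint and contain all the zeros. By Lemma~\ref{chart}, $[g_i]$ is a sum of some of the classes $[\ga_{x_k}]$. These classes are all equal in $H_1(B(p_i,30))$, and $[g_i]\neq0$, so each of them equals $[g_i]$. Thus $G_i$ satisfies the conclusion, a contradiction.
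\end{proof}

\section{Proof of Theorem~\ref{sweep}}\label{global}
In this section ``bounded'' means bounded in terms of $n$. We first enlarge $\Cc_*(M)$ by formal fillings of all small cycles of degree at least two.

\begin{lemma}\label{formal}
For each $\Lambda$ there is a chain complex $E\supset\Cc_*(M)$ with subcomplexes $E(S)\supset\Cc_*(S)$, defined for singular complexes $S$ of size at most $\Lambda$ and increasing with $S$, such that
\begin{enumerate}
\item $H_q(E(S))=0$ for $q\geq2$;
\item if the fundamental class of $M$ vanishes in $H_n(E)$, then $M$ admits a $\Lambda$-sweepout.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Cc'_*(S)\subset\Cc_*(S)$ consist of the $2$-cycles and all chains of degree at least $3$. Let $\mathcal P$ be the simplicial complex of flags $S_0\subsetneq\dots\subsetneq S_p$ of singular complexes of size at most $\Lambda$. Let $D\subset\Cc_*(\mathcal P)\otimes\Cc_*(M)$ be the subcomplex spanned by the elements $[S_0,\dots,S_p]\otimes c$ with $c\in\Cc'_*(S_0)$. Let $D(S)$ be spanned by those with $S_p\subset S$. The augmentation of the first factor gives chain maps $D\to\Cc_*(M)$ and $D(S)\to\Cc_*(S)$. Define $E$ and $E(S)$ to be their mapping cones.

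Coning to the vertex $S$ shows that $D(S)\to\Cc'_*(S)$ is a chain homotopy equivalence. So $E(S)$ has the homology of $\Cc_*(S)/\Cc'_*(S)$, which gives (1). In (2), some $n$-cycle of $D$ maps to a fundamental cycle of $M$. It involves finitely many flags, all with $p\leq n-2$. Let $T$ be the complex that they generate. Our cycle is then a cellular cycle of the corresponding space $\Ee$.
\end{proof}

We take $\Lambda=C_*V$, where $C_*(n)$ is large compared with the constants below; none of them depends on $\Lambda$. An element of $E$ has \emph{bounded size} if it lies in $E(S)$ for some $S$ of bounded size. By Lemma~\ref{formal}(1), a cycle of degree at least $2$ and bounded size bounds an element of bounded size.

Next we choose the covering. For a small $v_0=v_0(n)$, to be fixed below, put
$$\rho_0(x)=\sup\{r\leq1:\vol B(x,t)\geq v_0t^n\text{ for all }t\leq r\},\qquad
\rho(x)=\inf_y\Big(\rho_0(y)+\frac{d(x,y)}{1000}\Big).$$
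The function $\rho$ is positive and $10^{-3}$-Lipschitz, and $B(x,\rho(x))$ is $v_0$-noncollapsed. If $\rho(x)<1$, there is $y$ with $\rho_0(y)+d(x,y)/1000<\min(1,2\rho(x))$. Then $\vol B(y,\rho_0(y))=v_0\rho_0(y)^n$, and volume comparison gives
\begin{equation}\label{thin}
\vol B(x,\rho(x))\leq C(n)v_0\rho(x)^n.
\end{equation}

Take a maximal family of disjoint balls $B(x_i,\rho_i/10)$, where $\rho_i=\rho(x_i)$. The balls $B(x_i,\rho_i/4)$ cover $M$. Let $K$ be the nerve of the balls $B_i=B(x_i,\rho_i)$. The degree of its vertices is bounded independently of $v_0$, and
\begin{equation}\label{sum}
\sum_i\rho_i^n\leq C(n,v_0)V.
\end{equation}
Call a simplex of $K$ \emph{thick} if $\rho_i=1$ at all its vertices, and \emph{thin} otherwise. There are at most $C(n,v_0)V$ thick simplices.

\begin{lemma}\label{nerve}
There is $L=L(n)$ such that, for all small $v_0$, there is a map $f:M\to K$ with the following properties. The barycentric coordinate $f_i$ vanishes outside $B_i$ and is $L/\rho_i$-Lipschitz. The image of $f$ lies in the $n$-skeleton and misses the interiors of the thin $n$-simplices.
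\end{lemma}
\begin{proof}
Start from a partition of unity and descend through the skeleta. Suppose that the image lies in the $q$-skeleton, with Lipschitz constants $L'/\rho_i$. Let $\si$ be a $q$-simplex, where $q>n$, or $q=n$ and $\si$ is thin. If $v_0\leq v(n,L')$, the image misses a ball of radius $c(n,L')$ in the interior of $\si$. Otherwise a limit of rescaled balls $B_i$ would have a Lipschitz image containing $\si$, contrary to Theorem~\ref{known2}(1) and \eqref{thin}. Project each such $\si$ radially from the center of this ball to $\dl\si$. This multiplies $L'$ by at most $C(n,L')$, and the number of steps is bounded.
\end{proof}

Let $\si$ be a thin $(n-1)$-simplex. Choose a vertex $i=i(\si)$ with $\rho_i<1$, and put $U_\si=B(x_i,30\rho_i)$. The image of $f$ meets the open star of $\si$ only in the interior of $\si$. Collapsing everything else to $\infty$ gives a $C(n)L/\rho_i$-Lipschitz map $g_\si:M\to S^{n-1}$, equal to $\infty$ outside $B_i$.

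Choose $\ep(n)$ so that $\vol B_j>2\ep\vol B(x_i,10\rho_i)$ whenever $B_i$ meets $B_j$. We now fix $v_0$ so small that Lemma~\ref{nerve} holds and Proposition~\ref{circle} applies, with this $\ep$, to all the maps $g_\si$.

Take a smooth triangulation $\Tt$ of $M$ with ordered vertices and fundamental cycle $[\Tt]$. We take it so fine that its simplices have size at most $2$, their diameters and edge lengths are less than $\min\rho/100$, and $f$ has a simplicial approximation $\bar f$. Let $\Delta[a_0,\dots,a_q]=\sum_k[a_0,\dots,a_k]\otimes[a_k,\dots,a_q]$ be the Alexander--Whitney diagonal. Then
$$\Gamma=(\bar f\otimes1)\Delta[\Tt]=\sum_{\si\in K}\si\otimes F_\si$$
is an $n$-cycle of $\Cc_*(K)\otimes\Cc_*(\Tt)$. The sum of the $F_\si$ over the vertices $\si$ is $[\Tt]$. The chain $F_\si$ lies in $B(x_i,2\rho_i)$ for each vertex $i$ of $\si$, and it vanishes if $\si$ is a thin $n$-simplex.

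If $\si$ is a thin $(n-1)$-simplex, then $F_\si$ is a $1$-cycle, namely the cap product of $[\Tt]$ with the pullback of the cochain dual to $\si$. Since $\bar f(x)$ lies in the smallest simplex containing $f(x)$, it follows that $F_\si$ represents $[g_\si]$ in $H_1(U_\si)$.

The chains $F_\si$ may contain very many simplices. The next lemma replaces them by elements of bounded size.

\begin{lemma}\label{straight}
There is a chain map $\Psi:\Cc_*(\Tt)\to E$, chain homotopic to the inclusion, such that every $\Psi F_\si$ has bounded size. If $\si$ is a thin $(n-1)$-simplex, then $\Psi F_\si$ consists of boundedly many smooth paths of length at most $3\rho_{i(\si)}$, and it is homologous to $F_\si$ in $U_\si$.
\end{lemma}
\begin{proof}
For each vertex $a$ of $\Tt$, choose $i$ with $a\in B(x_i,\rho_i/4)$. Put $\Psi a=x_i$, and let $h(a)$ be a minimizing geodesic from $x_i$ to $a$. Sort the paths of length at most $\rho_i$ from $x_i$ to $x_j$ by homotopy in $B(x_i,2\rho_i)$, and choose in each class a smooth path of length at most $2\rho_i$. For an edge $ab$, let $\Psi(ab)$ be the chosen path in the class of $h(a)\cdot ab\cdot h(b)^{-1}$.

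The \emph{type} of a simplex is the list of values of $\Psi$ on its vertices and edges. We extend $\Psi$ so that its value depends only on the type and has bounded size. On triangles this is possible by Corollary~\ref{chains}(2), and in higher degrees by Lemma~\ref{formal}(1). In the same way $h$ extends to a chain homotopy with values of bounded size: use Corollary~\ref{chains}(2) on edges and Lemma~\ref{formal}(1) afterwards. By Lemma~\ref{count}, only boundedly many types occur in $F_\si$. Since the coefficients are in $\Z_2$, the lemma follows.
\end{proof}

Call a thin $(n-1)$-simplex $\si$ \emph{active} if $[g_\si]\neq0$ in $H_1(U_\si)$. Let $\kappa$ be the sum of the active simplices, and let $K_1$ be the subcomplex that they generate.

\begin{lemma}\label{loops}
One can assign to each vertex $a$ of $K_1$ a smooth loop $\ga_a$ of length at most $\rho_a$ so that the following hold.
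\begin{enumerate}
\item Let $\si$ be a thin $(n-1)$-simplex. If $\si$ is not active, then $\Psi F_\si$ bounds a $2$-chain of bounded size. If $\si$ is active and $a$ is any of its vertices, then $\Psi F_\si+\ga_a$ does.
\item If $ab$ is an edge of $K_1$, then $\ga_a$ and $\ga_b$ bound an annulus of area at most $C\rho_a^2$.
\item If $a$ is a vertex of a thin simplex of $\dl\kappa$, then $\ga_a$ bounds a $2$-chain of bounded size.
\end{enumerate}
\end{lemma}
\begin{proof}
For active $\si$, let $G_\si$ be the set given by Proposition~\ref{circle}. Let $\ga_a$ be the loop of some point of $G_\si$, for some active $\si$ containing $a$. If two active simplices share a vertex $a$, each of their sets fills more than half of $B_a$, so the sets intersect. Hence, for \emph{every} active $\si$ containing $a$, the loop $\ga_a$ is parallel in $B(x_a,50\rho_a)$ to the loops of $G_\si$, and it is homologous there to $F_\si$. Now (1) and (2) follow from Corollary~\ref{chains}.

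For (3), let $\tau$ be a thin $(n-2)$-simplex of $\dl\kappa$ containing $a$. All $(n-1)$-simplices $\si\supset\tau$ are thin, and an odd number of them are active. Since $\Gamma$ is a cycle, $\dl F_\tau=\sum_{\si\supset\tau}F_\si$. So $\ga_a$ is null-homologous in $B(x_a,50\rho_a)$, and Corollary~\ref{chains}(2) applies.
\end{proof}

Give each simplex of $K_1$ the regular Euclidean metric with unit edges, and multiply the line element by the affine function equal to $\rho_a^2$ at each vertex $a$. Let $d_1$ be the resulting path metric, which is infinite between components. A simplex containing $a$ has diameter at most $\min(1,2\rho_a^2)$.

Suppose that $d_1(a,b)\leq15$ for two vertices $a$ and $b$. Cut a shortest path into pieces of a small fixed Euclidean length, so that each lies in the open star of a vertex. These vertices form an edge path along which $\sum\rho^2\leq C$. The annuli of Lemma~\ref{loops}(2) along this path join into a single annulus of bounded area, which we can smooth and triangulate by a fixed number of triangles. Therefore
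\begin{equation}\label{tube}
d_1(a,b)\leq15\quad\Longrightarrow\quad\ga_a+\ga_b\text{ bounds a $2$-chain of bounded size.}
\end{equation}

Let $\Rr\supset K_1$ be the complex whose simplices are the sets of vertices of $d_1$-diameter at most $10$. Let $\Vv'$ be the set of vertices of the thin simplices of $\dl\kappa$.

\begin{lemma}\label{width}
There is a set $\Vv$ of at most $CV$ vertices of $K_1$ such that $\kappa=\dl w+\kappa_0$. Here $w$ is a chain in $\Rr$, and $\kappa_0$ is a chain in the subcomplex $\Rr_0$ spanned by the vertices within distance $15$ of $\Vv\cup\Vv'$.
\end{lemma}
\begin{proof}
We use the following theorem of \cite{LLNR,Pap}. There is $\ep_n>0$ such that a compact metric space whose unit balls have $(n-1)$-dimensional Hausdorff content less than $\ep_n$ admits a map to an $(n-2)$-dimensional polyhedron with fibers of diameter at most $2$.

Call a vertex $a$ \emph{heavy} if $\sum_{d_1(a,b)\leq5}\rho_b^{2n-2}\geq\ep'$, where $\ep'(n)<1$ is small. Thick vertices are heavy. Let $\Vv$ be a maximal set of heavy vertices at mutual distances greater than $10$. Since $\rho_b^{2n-2}\leq\rho_b^n$, inequality \eqref{sum} gives $|\Vv|\leq CV$. Let $X\subset K_1$ be spanned by the vertices at distance greater than $10$ from $\Vv$. None of them is heavy, so the unit balls of $(X,d_1)$ have content at most $C\ep'<\ep_n$. Applying the theorem in each component of $K_1$, we get a map $\psi:X\to P$ with $\dim P\leq n-2$.

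Triangulate $P$ so that the preimages of open stars have diameter at most $3$, and approximate $\psi$ simplicially on a subdivision of $X$. Send each vertex in the image to a vertex of $X$ within distance $1$ of the preimage of its star. Composing, we get a chain map $\alpha:\Cc_*(X)\to\Cc_*(\Rr)$ that vanishes in degree $n-1$. Both $\si$ and $\alpha(\si)$ lie in the simplex of $\Rr$ spanned by the vertices within distance $4$ of $\si$. So there is a chain homotopy $h$ from the inclusion to $\alpha$, carried by these simplices.

Write $\kappa=\kappa'+\kappa''$, where $\kappa'$ is the part in $X$. Then $\kappa=\dl h\kappa'+h\dl\kappa'+\kappa''$. The chains $\kappa''$ and $\dl\kappa'=\dl\kappa+\dl\kappa''$ lie within distance $11$ of $\Vv\cup\Vv'$. Hence $h\dl\kappa'+\kappa''$ lies in $\Rr_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sweep}]
Let $S_0$ be the $1$-dimensional singular complex that carries the loops $\ga_a$, $a\in\Vv$, and the chains $\Psi F_\si$ for thick $\si$ of dimension $n-1$ or $n$. Its size is at most $CV$. Call a singular $2$-chain \emph{admissible} if its boundary lies in $S_0$ and its size is at most $b$. Here $b=b(n)$ bounds the sizes of the $2$-chains formed below, all of which are defined independently of $b$.

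Choose admissible chains whose boundaries form a basis of the space spanned by the boundaries of all admissible chains. There are at most $CV$ of them. Adding them to $S_0$ gives a singular complex $S_*$ of size at most $CV$, and every admissible chain differs from a cycle by a chain in $S_*$.

Put $\bar E=E/E(S_*)$. An element of $\bar E$ has bounded size if it has a representative in $E(S\cup S_*)$ with $S$ of bounded size. Lemma~\ref{formal}(1), applied to $S_*$ and $S\cup S_*$, gives the following.

\smallskip
\noindent$(*)$ \emph{A cycle of $\bar E$ of bounded size bounds an element of bounded size, provided that its degree is at least $3$ or that it is represented by an admissible $2$-chain.}
\smallskip

We define a chain map $\Theta:\Cc_q(\Rr)\to E_{q+1}$, $q\leq n$, whose values on simplices have bounded size. Put $\Theta(a)=\ga_a$, use \eqref{tube} on edges, and use Lemma~\ref{formal}(1) in higher degrees.

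If $a$ is a vertex of $\Rr_0$, then \eqref{tube} and Lemma~\ref{loops}(3) give a $2$-chain $\Theta_0(a)$ of bounded size with $\dl\Theta_0(a)=\ga_a$ modulo $S_0$. For an edge $aa'$ of $\Rr_0$, the chain $\Theta(aa')+\Theta_0(a)+\Theta_0(a')$ is admissible. So by $(*)$ we can extend $\Theta_0$ to maps $\Cc_q(\Rr_0)\to\bar E_{q+2}$, $q\leq n-1$, with values of bounded size on simplices and with $\dl\Theta_0+\Theta_0\dl=\Theta$. By Lemma~\ref{width},
\begin{equation}\label{model}
\Theta\kappa+\Theta_0\dl\kappa=\dl(\Theta w+\Theta_0\kappa_0)\quad\text{in }\bar E.
\end{equation}

Order the vertices of $K$, and consider the $n$-cycle
$$\Gamma'=(1\otimes\Psi)\Gamma+(1\otimes\Theta)\Delta\kappa+(1\otimes\Theta_0)\Delta\dl\kappa=\sum_{\si\in K}\si\otimes e_\si$$
of $\Cc_*(K)\otimes\bar E$. Each $e_\si$ has bounded size, because $K$ has bounded degree. We claim that $\Gamma'$ is a boundary.

If $\dim\si=n$, then $e_\si=0$. If $\dim\si=n-1$, then modulo $S_0$ we have $e_\si=\dl c_\si$ for a singular $2$-chain $c_\si$ of bounded size. For thin $\si$ this is Lemma~\ref{loops}(1), and for thick $\si$ we take $c_\si=0$. Add $\dl\sum\si\otimes c_\si$ to $\Gamma'$. Only simplices of dimension at most $n-2$ remain, and the coefficients of the $(n-2)$-simplices are cycles. They are represented by admissible chains, since all the identities between $1$-chains used so far hold modulo $S_0$. By $(*)$ we can remove these terms in the same way. We continue down to the vertices. At each later step the top coefficients are cycles of bounded size and of degree at least $3$, so $(*)$ applies. This proves the claim.

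Apply the augmentation to the first factor. It follows that $\Psi[\Tt]+\Theta\kappa+\Theta_0\dl\kappa$ is a boundary in $\bar E$. By \eqref{model} and Lemma~\ref{straight}, so is $[\Tt]$. Since $H_n(E(S_*))=0$, the cycle $[\Tt]$ is a boundary in $E$. Lemma~\ref{formal}(2) completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{minmax}}\label{mm}
No curvature assumption is made in this section. We use the viscosity method of T.~Rivi\`ere \cite{Ri} and the regularity theory of \cite{PR}, in the form given by A.~Pigati \cite[Sections 1.2 and 2]{Pi}.

\begin{theorem}\label{visc}
Let $\Sigma$ be a closed connected surface and $M'$ a closed Riemannian manifold. The $W^{2,4}$ immersions $\Phi:\Sigma\to M'$ form a complete Finsler manifold for the norm $\|w\|_{L^\infty}+\|\nabla w\|_{L^\infty}+\|\nabla^2w\|_{L^4}$, taken in the induced metric. The functionals
$$\Aa_\lambda(\Phi)=\area(\Phi)+\lambda^4\int_\Sigma|\mathrm{II}_\Phi|^4$$
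are $C^1$, and $\|d\Aa_{\lambda'}-d\Aa_\lambda\|\to0$ as $\lambda'\downarrow\lambda>0$, uniformly on sublevel sets of $\Aa_\lambda$.

Suppose that $\Sigma$ is oriented, that $\lambda_k\to0$, and that smooth immersions $\Phi_k$ satisfy
$$\|d\Aa_{\lambda_k}(\Phi_k)\|\leq\lambda_k^5,\qquad\lambda_k^4\log(1/\lambda_k)\int_\Sigma|\mathrm{II}_{\Phi_k}|^4\to0,\qquad\area(\Phi_k)\to\beta\in(0,\infty).$$
Then $M'$ contains a closed branched minimal surface of area at most $\beta$ and genus at most that of $\Sigma$.
\end{theorem}

A \emph{pinched surface} is a complex $F$ of convex cells obtained from a closed, possibly disconnected, surface $\tilde F$ by identifying some vertices. Let $\Mm^a(F)$ be the space of continuous maps $F\to M$ that are $C^1$ on each cell and have area less than $a$. It carries the topology of $C^1$ convergence on cells.

\begin{lemma}\label{deform}
Suppose that $M$ contains no closed branched minimal surface whose area and genus are both at most $A$. Let $F$ be a pinched surface such that each component of $\tilde F$ has Euler characteristic at least $2-A$. Then for $0<\ep<a\leq A$ the inclusion $\Mm^\ep(F)\subset\Mm^a(F)$ is a weak homotopy equivalence.
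\end{lemma}
\begin{proof}
Embed $M$ in a Euclidean space, and let $\Pi$ be the nearest point projection of a tubular neighborhood. We may allow maps into this neighborhood and measure area after applying $\Pi$. The area is continuous on $C^0\cap W^{1,2}$. Piecewise $C^1$ maps are dense in this space: make a map constant near the vertices and mollify it elsewhere. The weak homotopy type of an open set does not change on passing to a dense, continuously embedded Fr\'echet space \cite{Pal}. So we may use $C^0\cap W^{1,2}$ maps instead, or smooth maps when the domain is a smooth surface.

\emph{Step 1: $F=\Sigma$ is a connected surface.} Let $u:(D^j,\dl D^j)\to(\Mm^a,\Mm^\ep)$ be a continuous family of smooth maps, $j\geq0$. Let $M'$ be the product of $M$ with a large flat $4$-torus. By the monotonicity formula, a connected minimal surface in $M'$ of area at most $A$ has diameter at most $C(M,A)$. Its torus component therefore lifts to a harmonic map to $\R^4$, which is constant. So $M'$ satisfies the same hypothesis as $M$.

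Fix an embedding $\iota:\Sigma\to\R^4$. For small $t$, the immersions $(u,t\iota)$ into $M'$ satisfy the same strict area bounds as $u$. Consider all families of immersions homotopic to this one, relative to $\dl D^j$, through immersions of area less than $a$. Let $\beta(\lambda)$ be the infimum of $\max\Aa_\lambda$ over these families. Then $\beta(\lambda)\downarrow\beta(0)<a$ as $\lambda\downarrow0$. If $\beta(0)<\ep$, projecting to $M$ gives the required homotopy.

Suppose that $\beta(0)\geq\ep$. We apply Struwe's monotonicity argument, checking that it respects the constraint on the area. Since $\beta$ is monotone, there are points of differentiability $\lambda_k\to0$ with $\lambda_k\log(1/\lambda_k)\beta'(\lambda_k)\to0$. Fix $\lambda=\lambda_k$ with $k$ large, and put $\lambda'=\lambda+h$ with $h>0$ small. On the set
$$Z=\{\Aa_\lambda\geq\beta(\lambda)-h,\ \Aa_{\lambda'}\leq\beta(\lambda')+2h\}$$
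we have $4\lambda^3\int|\mathrm{II}|^4\leq\beta'(\lambda)+4$. We claim that $\|d\Aa_\lambda\|<\lambda^5/2$ at some point of $Z$.

If not, choose a family with $\max\Aa_{\lambda'}\leq\beta(\lambda')+h<a$. Take a descending pseudo-gradient field for $\Aa_\lambda$ of norm at most $1$. Cut it off so that it vanishes outside $Z$ and is unchanged where $\Aa_\lambda\geq\beta(\lambda)-h/2$ and $\Aa_{\lambda'}\leq\beta(\lambda')+h$. For small $h$ its flow does not increase $\Aa_{\lambda'}$, so it keeps the area of the family below $a$. It also fixes the boundary maps. In unit time it brings $\max\Aa_\lambda$ down to $\beta(\lambda)-h/2$, which is impossible. This proves the claim.

Smooth the resulting immersions. If $\Sigma$ is not orientable, lift them to its orientation cover. Averaging variations over the deck group shows that this at most doubles $\|d\Aa_\lambda\|$. Theorem~\ref{visc} now gives a closed branched minimal surface of genus at most $A$. Its area is at most $\beta(0)$ if $\Sigma$ is orientable, and at most $2\beta(0)$ otherwise. We therefore read the hypothesis of the lemma with the following convention, used again below: \emph{the excluded surfaces are those of area at most $2A$ and genus at most $A$}, and the torus is chosen large in terms of $2A$. With it we have a contradiction in both cases.

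\emph{Step 2: $F$ is a surface with components $\Sigma_k$.} The space $\Mm^a(F)$ is the union of the open boxes $\prod_k\Mm^{a_k}(\Sigma_k)$ with $\sum a_k\leq a$. Finite intersections of boxes are boxes, and inclusions between boxes are weak equivalences by Step 1. By induction and the gluing theorem for open covers, the inclusion of a box into any finite union of boxes containing it is a weak equivalence. By compactness the same holds for the whole union. This applies to both $\Mm^\ep(F)$ and $\Mm^a(F)$.

\emph{Step 3: the general case.} Let $p_1,\dots,p_m\in\tilde F$ be the points that are identified. Evaluation at these points is a Serre fibration $\Mm^a(\tilde F)\to M^m$. Indeed, a short homotopy $c_k(t)$ of the values lifts to
$$\Pi\Big(u+\sum_k\psi_k\cdot(c_k(t)-u(p_k))\Big),$$
where $\psi_k$ is a logarithmic cutoff function equal to $1$ at $p_k$. When the supports and energies of the $\psi_k$ are small, the area increases arbitrarily little, uniformly on a compact family. A general homotopy is a finite succession of short ones. The same holds for $\Mm^\ep(\tilde F)$. By Step 2 the inclusion is a weak equivalence of fibrations over $M^m$. So it restricts to a weak equivalence over the partial diagonal that defines $F$.
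\end{proof}

We next turn a sweepout into a family of pinched surfaces.

\begin{lemma}\label{pinch}
Suppose that $M$ admits a $\Lambda$-sweepout. Then there are a finite $n$-dimensional simplicial complex $N$, a map $\varphi:N\to M$ that is smooth on simplices and nonzero on $H_n$, and a map $\pi:N\to\R^{n-2}$ that is affine on simplices, such that the following hold.
\begin{enumerate}
\item Each $(n-1)$-simplex lies in exactly two $n$-simplices, and $\pi$ is injective on each $(n-2)$-simplex.
\item Each component $F$ of a fiber of $\pi$ is a point or a pinched surface. The area of $\varphi|_F$ is at most $C(n)\Lambda$, and the components of $\tilde F$ have Euler characteristic at least $-C(n)\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first replace $T$ by a complex of bounded degree. Embed $T$ in $\R^{2n}$, and push it by radial projections into the $(n-2)$-skeleton of a fine cubical grid. This gives a map $\psi:T\to T'$ to a finite subcomplex of that skeleton. Let $S=\bigcup_tS_t$, and let $\Ee'$ be the smallest subcomplex of $T'\times|S|$ containing $(\psi\times\mathrm{id})(\Ee)$. Then $\Ee'\to M$ is nonzero on $H_n$. If the grid is fine, the preimage under $\psi$ of all cubes containing a given cube $Q$ lies in the open star of a single vertex $t$. So all cells $Q\times\Delta$ of $\Ee'$ have $\Delta\in S_t$.

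Take an $n$-cycle in the second barycentric subdivision of $\Ee'$ with nonzero image in $H_n(M)$. Each $(n-1)$-simplex lies in an even number of its $n$-simplices. Pair these, glue disjoint copies of the $n$-simplices accordingly, and subdivide once more. This defines $N$ and $\varphi$, together with a map $q:N\to T'$. Each $n$-simplex of $N$ maps affinely into a cell $Q\times\Delta$, and each cell receives at most $C(n)$ of them. The size of $\varphi$ on such a simplex is at most the size of $\Delta$. Hence the $n$-simplices whose $q$-images meet a given cube have total size at most $C(n)\Lambda$.

Let $P:\R^{2n}\to\R^{n-2}$ be linear and injective on each cube of $T'$. Define $\pi$ by a small generic perturbation of $P\circ q$ at the vertices, so that (1) holds. Since $P$ is finite-to-one on the compact set $T'$, the $q$-image of a component $F$ of a fiber has very small diameter. So the $n$-simplices that meet $F$ have total size at most $C(n)\Lambda$. This bounds the area of $\varphi|_F$.

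The fiber meets the $(n-2)$-skeleton in finitely many points. Elsewhere it is a surface, because $\pi$ is a submersion on all simplices of dimension $n-1$ and $n$. So $F$ is a point or a pinched surface. Finally, $\tilde F$ is glued from at most $C(n)\Lambda$ convex polygons with at most $n+1$ sides, which bounds the Euler characteristics.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{minmax}]
Take $N,\varphi,\pi$ from Lemma~\ref{pinch}, and put $A=C(n)\Lambda+2$ with the constant of that lemma. Suppose that $M$ contains no closed branched minimal surface of area at most $2A$ and genus at most $A$. Then Lemma~\ref{deform} applies to every component of every fiber. We first show that, for each $\ep>0$, the map $\varphi$ is homotopic to a map $\varphi_1$ that is piecewise $C^1$, with area less than $\ep$, on each of these components.

Subdivide $N$ so that $\pi$ is simplicial onto a complex in $\R^{n-2}$. For a simplex $\si$ of this complex, let $N_\si$ be the fiber over its barycenter. A simplex mapped onto $\si$ is a join $\Delta_0*\dots*\Delta_j$, and it meets $N_\si$ in the cell $\Delta_0\times\dots\times\Delta_j$. The maps $(t,y_0,\dots,y_j)\mapsto\sum t_ky_k$ define a map $\si\times N_\si\to N$, which is a homeomorphism over the interior of $\si$. Over a face $\tau$ it factors through a map $N_\si\to N_\tau$ that is a projection on each cell.

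Composition with $N_\si\to N_\tau$ does not increase area, because each $2$-cell $P$ of $N_\tau$ is the image of at most one $2$-cell. Indeed, the interior of $P$ lies in the interior of an $n$-simplex of the original triangulation, where the fibers are parallel planes. Two polygons with disjoint interiors in one such plane cannot both converge to $P$.

We construct the homotopy by induction on $\dim\si$. For each component $F$ of $N_\si$, we require it to induce a continuous map $\si\times[0,1]\to\Mm^A(F)$ that sends $\si\times\{1\}$ into $\Mm^\ep(F)$. For each face $\tau$, the component $F$ maps into a single component of $N_\tau$. So the required map is already defined on $\si\times\{0\}\cup\dl\si\times[0,1]$, with the right area bounds. Lemma~\ref{deform} extends it over $\si\times[0,1]$; the extension is trivial if $F$ is a point. These maps descend to a homotopy on $N$, which ends in $\varphi_1$.

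Compose $\varphi_1$ with a fixed smooth map $M\to S^n$ of odd degree, obtaining $\varphi_2:N\to S^n$. This map is nonzero on $H_n$. The number of components of a fiber is bounded independently of $\ep$. So for any $p>0$ we can choose $\ep$ so small that, by Crofton's formula, a random great $(n-2)$-sphere meets $\varphi_2(\pi^{-1}(z))$ with probability less than $p$, for every $z$. By compactness, the same holds for $\varphi_2(\pi^{-1}(\tau))$ whenever $\tau$ is a simplex of a sufficiently fine standard triangulation of a cube containing $\pi(N)$.

Assign independent uniformly random points of $S^n$ to the vertices of this triangulation. The points assigned to an $(n-2)$-simplex $\tau$ span a uniformly random great $(n-2)$-sphere. The event that this sphere meets $\varphi_2(\pi^{-1}(\tau))$ has probability less than $p$. It is independent of the events for the simplices disjoint from $\tau$, that is, for all but $C(n)$ simplices. If $p=p(n)$ is small, the Lov\'asz local lemma \cite{EL} gives an assignment for which none of these events occurs.

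Interpolating linearly and normalizing, we get a map $s$ from the cube to $S^n$ with $\varphi_2(y)\neq-s(\pi(y))$ for all $y\in N$. So $\varphi_2$ is homotopic to $s\circ\pi$, which is zero on $H_n$. This contradiction shows that $M$ contains a closed branched minimal surface of area at most $2A$ and genus at most $A$. Since $\Lambda\geq1$, the theorem follows.
\end{proof}

\end{document}
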